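# Correlation energy of a dense electron gas in a quantizing magnetic field: a proof for any number of Landau levels

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the exact ground-state energy of the three-dimensional electron gas in a uniform magnetic field, with the thermodynamic limit taken first. We prove a high-density expansion of the Gell-Mann–Brueckner type through the constant term, with a remainder that vanishes as a power of the coupling parameter $r_B$. Any number of Landau subbands may be occupied, provided the Fermi level is not at a subband edge. The constant consists of a ring term, a second-order exchange term, and a term due to the transfer of electrons between subbands.

## I. Introduction

Gell-Mann and Brueckner [1] found that the correlation energy per particle of a dense electron gas behaves as $0.0622\ln r_s+\text{const}$ rydbergs. A quantizing field changes the problem, because it replaces the Fermi sphere by finitely many one-dimensional subbands. Following Steinberg and Ortner [2], we use the parameters

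$$r_B=\frac1{\pi a_Bk_F},\qquad t=\frac{\epsilon_F}{\hbar\omega_c}.\tag{1}$$

Here $\epsilon_F=\hbar^2k_F^2/2m$ is the Fermi energy of the ideal gas, measured from the bottom of the lowest subband. We allow $t>1$. The subband $j=(n,\sigma)$, with Landau index $n\ge0$ and spin $\sigma=\pm1$, begins at $E_j\epsilon_F$, where $E_j=[n+(1+\sigma)/2]/t$. If $E_j<1$, it is occupied up to the wave number $k_jk_F$, where $k_j=\sqrt{1-E_j}$.

**Theorem.** *Let $t>0$ not be an integer. There is $\delta>0$ such that, as $r_B\to0$, the ground-state energy per particle in rydbergs, in the thermodynamic limit defined in Sec. II, satisfies*

$$\epsilon_g=\frac{A_0(t)}{r_B^2}+\frac{A(t)}{r_B}+B(t)\ln r_B+C(t)+O(r_B^\delta).\tag{2}$$

*With sums over the occupied subbands,*

$$B(t)=\frac1{8\pi^2t}\,\frac{\sum_{j,j'}(k_j+k_{j'})^{-1}}{\sum_jk_j}.\tag{3}$$

*The other coefficients are given in Eq. (20).*

For $t<1$, the coefficient $A(t)$ is due to Danz and Glasser [3], and $B(t)=1/16\pi^2t$ to Horing, Danz and Glasser [4]. Steinberg and Ortner [2] arranged the series in the form (2) and studied $C(t)$ for small $t$. They later evaluated its ring part for all $t<1$ [5]. Numerical ring sums are given in Ref. [6], and the exchange energy with a second Landau level in Ref. [7].

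These calculations select classes of diagrams and do not bound the rest. Such a bound is not obvious, since the Fermi surface is perfectly nested and is unstable to density waves [8]. Rigorous results are available at zero field. They were first obtained in the mean-field scaling [9,10]. Chen, Ma and Zhao [11] recently reached the constant term in the thermodynamic limit, with an $o(1)$ remainder. We know of no such result in a magnetic field. The theorem makes Eq. (2) a statement about the exact ground state, gives a power-law remainder, and removes the restriction to one subband.

As in Ref. [11], we separate small and large momentum transfers and use a localized squeezed trial state. The treatment of particle–hole pairs as approximate bosons follows Refs. [9,10,12]. The heat-kernel representation of energy denominators is borrowed from Ref. [13], and the picture of the magnetized gas as an array of wires from Ref. [14]. We treat large transfers by a commutator identity in the true ground state. For small transfers we obtain the lower bound from Kronig's identity [15], averaged over guiding centers.

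Section II defines the model and treats exchange. Section III derives the theorem from two propositions, which are proved in the appendixes.

## II. Exchange energy

We set $\hbar=2m=k_F=1$. The Coulomb coupling is then $g=2\pi r_B$, and $l_B^2=2t$. The electrons occupy a cube of side $L$ with magnetic periodic boundary conditions, where $N_\phi=L^2/4\pi t$ is an integer. The Hamiltonian is

$$H=\sum_ih_i+gV[v],\qquad V[w]=\sum_{i<i'}\frac1{L^3}\sum_{q\ne0}\hat w(q)e^{iq\cdot(x_i-x_{i'})},\qquad \hat v=\frac{4\pi}{q^2}.\tag{4}$$

The omitted mode $q=0$ accounts for the background. The Pauli operator $h$ has the eigenvalues $E_j+k^2$, $k\in(2\pi/L)\mathbb Z$, each $N_\phi$-fold degenerate. We let $L\to\infty$ with $N$ a multiple of $N_\phi$ and $N/L^3\to\rho=\sum_jk_j/4\pi^2t$. Equation (2) is asserted for both the upper and the lower limit.

Constants $C$ depend only on $t$. From here on, $\lesssim$ and $O(\cdot)$ may hide a factor $C\ln^C(1/g)$. We drop terms whose contribution per volume vanishes as $L\to\infty$ at fixed $g$, and write $\int_q=\int d^3q/(2\pi)^3$.

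In the Landau representation,

$$e^{iq\cdot x}=F(q_\perp)\otimes U(q_\perp)\otimes(k\to k+q_z).\tag{5}$$

The unitary $U$ acts on the $N_\phi$ guiding centers. The unitary $F$ acts on $j$ and conserves spin. With $X=tq_\perp^2$ and $n'\ge n$, one has $|F_{j'j}|^2=(n!/n'!)X^{n'-n}e^{-X}[L_n^{n'-n}(X)]^2$, and $F_{jj}=1+O(q_\perp^2)$.

Let $P=\mathbf 1(h<1)$, $Q=1-P$ and $\varepsilon=|h-1|$, and let $\Omega$ be the Fermi sea. Put $G^-_\tau=Pe^{-\tau\varepsilon}$ and $G^+_\tau=Qe^{-\tau\varepsilon}$. The free density correlation function is

$$S_\tau(q)=\lim L^{-3}\,{\rm Tr}[G^-_\tau e^{-iq\cdot x}G^+_\tau e^{iq\cdot x}]=\frac1{8\pi^2t}\sum_{j,j'}|F_{j'j}|^2\int dp\,e^{-\tau[E_{j'}+(p+q_z)^2-E_j-p^2]},\tag{6}$$

with the integral restricted to $E_j+p^2<1<E_{j'}+(p+q_z)^2$. Since $t$ is not an integer,

$$\mathbf 1(\varepsilon\le\zeta)(x,x)\le C\zeta\quad(L^{-1}\le\zeta\le1),\qquad S_0(q)\le C\min(|q|,1),\qquad S_\tau(q)\le\frac C{1+\tau}.\tag{7}$$

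The energy per volume of $\Omega$ is $e_0+ge_1$, where

$$e_0=\frac1{4\pi^2t}\sum_j\Big(E_jk_j+\frac{k_j^3}3\Big),\qquad e_1=-\frac12\int_q\hat v\,[\rho-S_0(q)].\tag{8}$$

Exchange shifts the energy at the Fermi points of subband $j$ by $g\mu_j$, where

$$\mu_j=-\int_q\hat v(q)\sum_{j'\,\rm occ}|F_{j'j}(q_\perp)|^2\,\mathbf 1(|k_j-q_z|<k_{j'}).\tag{9}$$

Unequal shifts move electrons between subbands. The densities of states are $\nu_j=1/8\pi^2tk_j$. The minimum of $\sum_j(\delta\rho_j^2/2\nu_j+g\mu_j\delta\rho_j)$ under the condition $\sum_j\delta\rho_j=0$ is $g^2c_p$, with

$$c_p=-\frac12\sum_j\nu_j(\mu_j-\bar\mu)^2,\qquad\bar\mu=\frac{\sum_j\nu_j\mu_j}{\sum_j\nu_j}.\tag{10}$$

This is an anomalous term in the sense of Kohn and Luttinger [16]. It vanishes for $t<1$.

## III. Calculation of the correlation energy

We write the Coulomb potential as a superposition of Gaussians,

$$v=\int_0^\infty\gamma_p\,dp,\qquad\gamma_p(x)=\pi^{-1/2}e^{-p^2x^2/4},\qquad\hat\gamma_p=8\pi p^{-3}e^{-q^2/p^2}.\tag{11}$$

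Let $M=g^{-\alpha_0}$, where $\alpha_0>0$ is a small exponent, and let $\kappa=M^4\sqrt g$. The ranges $p<\kappa$, $\kappa<p<M$ and $p>M$ define $v_<$, $v_m$ and $v_>$. Let $\mathcal S=\sum_{j\,\rm occ}\mu_j(N_j-\langle N_j\rangle_\Omega)$, where $N_j$ counts the electrons in subband $j$. For $\lambda,\lambda'\in[0,1]$ put

$$H(\lambda,\lambda')=\sum_ih_i+gV[v_<+\lambda v_m+\lambda'v_>]+g(1-\lambda)\mathcal S.\tag{12}$$

Thus $H(1,1)=H$. Let $E(\lambda,\lambda')$ be the ground-state energy of (12) minus its expectation in $\Omega$, per volume. Let $E^M\ge E$ be the same quantity in the *restricted space*, in which only orbitals with $\varepsilon\le2M^2$ may be occupied.

The second-order energy is the bilinear form

$$e_2[w,w']=-\frac12\int_q\hat w\hat w'I(q)+x[w,w'],\qquad I(q)=\int_0^\infty S_\tau(q)^2d\tau,\tag{13}$$

$$x[w,w']=\frac12\int_0^\infty d\tau\int_q\int_k\hat w(q)\hat w'(k)\lim L^{-3}\,{\rm Tr}[G^-_\tau e^{-iq\cdot x}G^+_\tau e^{ik\cdot x}G^-_\tau e^{iq\cdot x}G^+_\tau e^{-ik\cdot x}].\tag{14}$$

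With $u_j=2k_j$ and $f(z)=\ln(1+z)-z$, the long-wavelength ring energy is

$$e_s=\int_q|q_z|\int_{-\infty}^\infty\frac{dy}{4\pi}f\big(g\hat v_<(q)R(y)\big),\qquad R(y)=\frac1{4\pi^2t}\sum_j\frac{u_j}{y^2+u_j^2}.\tag{15}$$

For sufficiently small $\alpha_0$ we prove the following.

**Proposition 1** (Appendixes A and B). *With $e_h=e_2[v_m,v_m+2v_<]$,*

$$E(1,1)\ge E(0,0)+g^2e_h-O(g^2M^{-1/2}),\qquad E^M(1,1)\le E^M(0,0)+g^2e_h+O(g^2M^{-1/2}).$$

**Proposition 2** (Appendixes C and D). *Both $E(0,0)$ and $E^M(0,0)$ equal $e_s+g^2c_p+O(g^2M^{-1})$.*

Together they give $E(1,1)=e_s+g^2(e_h+c_p)+O(g^2M^{-1/2})$. It remains to remove the cutoffs.

### A. Ring approximation

Put $s(q)=|q_z|/8\pi^2t$. For small $q$, the terms $j'=j$ of Eq. (6) equal $s(q)e^{-\tau u_j|q_z|}$, up to relative errors $O(|q|)$ in the prefactor and in the exponent. The other terms sum to $O(q^2/(1+\tau))$. Hence

$$S_0=\sum_js(q)+O(q^2),\qquad I=c_0|q_z|+O(q^2),\qquad c_0=\int\frac{R^2dy}{4\pi}=\frac1{128\pi^4t^2}\sum_{j,j'}\frac1{k_j+k_{j'}}.\tag{16}$$

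Since $I$ is bounded, the direct part of $e_h$ is $-\frac12\int_q(\hat v^2-\hat v_<^2)I+O(M^{-1})$. In this integral we add and subtract $c_0|q_z|\mathbf 1(|q|<1)$.

The derivative of $f(z)+z^2/2$ lies between $0$ and $\min(z,z^2)$, and $\hat v-\hat v_<\le\min(\hat v,4\pi/\kappa^2)$. The term containing $c_0|q_z|$ therefore combines with $e_s$ to give

$$\int_{|q|<1}|q_z|\int\frac{dy}{4\pi}f(g\hat vR)+O(g^3/\kappa^2).$$

In the subtracted term, dropping $\hat v_<^2$ costs $O(g^2\kappa)$ by Eq. (16). Finally, $\int_0^1q^3f(a/q^2)dq=\frac14a^2(\ln a-\frac12)+O(a^3)$. The total direct contribution is thus $g^2[c_0\ln g+c_r+O(M^{-1})]$, where

$$c_r=\int\frac{dy}{4\pi}R^2\Big[\ln(4\pi R)-\frac12\Big]-\frac12\int_q\hat v^2\big[I(q)-c_0|q_z|\mathbf 1(|q|<1)\big].\tag{17}$$

### B. Second-order exchange term

For $0\le\hat w,\hat w'\le\hat v$ we have

$$|x[w,w']|\le Cw(0),\qquad|x[w,w']|^2\le\frac14\int_q\hat w^2I\;\int_q\hat w'^2I.\tag{18}$$

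The second bound is the Schwarz inequality, since the exchange term is the direct term with the two particles swapped.

For the first bound, the Schwarz inequality bounds the trace per volume in Eq. (14) by $S_{2\tau}(k)$. Moreover,

$$\int_k\hat vS_\tau\le C\Big(\int\frac{|G^-_\tau(0,y)|^2}{y^2}dy\int|G^+_\tau(0,y)|^2dy\Big)^{1/2}.$$

The second integral is at most $C\max(\tau^{-3/2},\tau^{-1})$. Both $\sup|G^-_\tau|$ and $\int|G^-_\tau|^2$ are at most $C/(1+\tau)$. Splitting the first integral at $|y|=(1+\tau)^{1/3}$ bounds it by $C(1+\tau)^{-5/3}$. The square root of the product is integrable in $\tau$, which proves the first bound.

We apply the first bound to the terms containing $v_<$, for which $v_<(0)\le C\kappa$, and the second to the other terms containing $v_>$. This shows that

$$c_x=x[v,v]\tag{19}$$

exists as the limit of Gaussian ultraviolet cutoffs, and that $x[v_m,v_m+2v_<]=c_x+O(M^{-1/2})$.

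The energy per volume is therefore $e_0+ge_1+g^2(c_0\ln g+c_r+c_x+c_p)+O(g^2M^{-1/2})$. Our energy unit is $4/g^2$ rydbergs. The theorem follows with $\delta=\alpha_0/3$ and

$$A_0=\frac{e_0}{\pi^2\rho},\qquad A=\frac{2e_1}{\pi\rho},\qquad B=\frac{4c_0}\rho,\qquad C=\frac4\rho\big(c_0\ln2\pi+c_r+c_x+c_p\big).\tag{20}$$

## IV. Conclusions

Equation (2) holds for the exact ground state at every noninteger filling. No assumption was made on the symmetry of that state, so a density wave cannot affect the energy to this order.

For $t<1$ we recover $A_0=1/3\pi^2$, the coefficients of Refs. [3,4], and the ring constant of Ref. [2]. The exchange constant must be taken from Eq. (14). When all four lines lie in the lowest level, its transverse factor is $e^{-t(q_\perp^2+k_\perp^2)}\cos[2t(q\times k)_z]$. The cosine arises because the matrices $U$ do not commute. In the same normalization, the preprint version of Ref. [2] has $2e^{-2t(q_\perp^2+k_\perp^2)}$. We have not compared with the published erratum.

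If $t\to\infty$ with its fractional part bounded away from zero, the sums in Eq. (3) become integrals $4t\int_0^1k\,dk$, and $B(t)\to(1-\ln2)/\pi^2$. This is half the zero-field coefficient. The high-density and weak-field limits therefore do not commute.

The exponent $\delta$ is small and has not been optimized. The remainder is not claimed to be uniform as $t$ approaches zero or an integer.

## Appendix A: A priori estimates

Let $c(f)$ annihilate the orbital $f$. We write $a(f)=c(f)$ for $f$ in the range of $Q$, and $a(f)=c^*(f)$ for $f$ in the range of $P$. Positions include spin. Put

$$a_+(x)=a(Q\delta_x),\qquad a_-(x)=a(P\delta_x),\qquad b=a_-a_+,\qquad n_\pm=a_\pm^*a_\pm.$$

Let $\mathcal N$ count the excitations, and let $\mathcal K$ be the sum of their energies $\varepsilon$. For a state $\Psi$ put $Y=g^2+\langle\mathcal K\rangle/L^3$ and $\mathfrak n=\langle\mathcal N\rangle/L^3$. By Eq. (7),

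$$\mathfrak n\le C\zeta+Y/\zeta\qquad(g\le\zeta\le1).\tag{A1}$$

Consider a family $f_x=D\delta_x$, where $\|D\|\le1$ and the range of $D$ lies in that of $P$ or of $Q$. We call it $\Gamma$-regular if $\|\mathbf 1(\varepsilon\le\zeta)f_x\|^2\le\Gamma\zeta$ for $g\le\zeta\le1$. If $D$ is a function of $(j,k)$, this holds with $\Gamma=C$. A regular hole family satisfies $\|f_x\|^2\le\Gamma$.

**Lemma.** *Let $f_x$ and $f'_y$ be $\Gamma$-regular, and let one of them have squared norm at most $\Gamma$. For every finite measure $w\ge0$,*

$$L^{-3}\iint w(x-y)\|a(f_x)a(f'_y)\Psi\|^2\lesssim\Gamma\|w\|_1Y.$$

*Proof.* Split both fields into the shell $\varepsilon\le g$, dyadic shells up to $\varepsilon=1$, and the top shell $\varepsilon>1$. For each pair of shells, move the field in the lower shell to the left and replace it by its norm. If both are in the top shell, use the bounded field. Let $\zeta$ be the upper edge of the higher shell, with $\zeta=1$ for the top shell. The squared norm is at most $\Gamma\zeta$. The integral over the other field is at most the number of excitations in its shell, which is at most $CL^3Y/\zeta$. There are $O(\ln(1/g))$ shells. ∎

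Now let $w=\int_{p_1}^\infty\vartheta(p)\gamma_p\,dp$, with $0\le\vartheta\le1$ and $p_1\ge\sqrt g$. At fixed $N$ we may restore its zero mode. Then $w\ge0$ and $\|w\|_1\le Cp_1^{-2}$. Normal ordering gives

$$V[w]-\langle V[w]\rangle_\Omega={:}\Sigma[w]{:}+(W_4+W_3+{\rm h.c.})+W_2,\tag{A2}$$

$$W_4=\tfrac12\iint w\,b\,b,\qquad W_3=\iint w\,(n_+-n_-)\,b,\qquad W_2=W_{++}+W_{--}+\iint w\,(b^*b-n_+n_-).$$

Here $W_{\pm\pm}=\frac12\iint w\,{:}n_\pm n_\pm{:}\ge0$, and ${:}\Sigma{:}$ is the normal-ordered one-body operator with

$$\Sigma[w]=-L^{-3}\sum_q\hat w\,e^{iq\cdot x}Pe^{-iq\cdot x}.$$

The Hartree term is absent because the density of $\Omega$ is constant up to exponentially small corrections.

We have $\|\Sigma[w]\|\le C\min(w(0),\sup\hat w)$. Splitting the sum at $|q|=1$ gives $\|\Sigma[w]\|\le C$. By Eq. (5) and rotational symmetry, $\Sigma[w]$ agrees with an operator diagonal in $(j,k)$, up to a term whose norm vanishes as $L\to\infty$.

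The lemma controls every term of $W_2$ except $W_{++}$. Since $\gamma_p$ is positive definite,

$$\Big|\Big\langle\iint\gamma_pn_\pm b\Big\rangle\Big|^2\le\big\langle2W_{\pm\pm}[\gamma_p]+\gamma_p(0)\mathcal N\big\rangle\Big\langle\iint\gamma_pb^*b\Big\rangle.$$

The last factor is $O(L^3p^{-3}Y)$. Integration over $p$ yields

$$|\langle W_3+W_3^*+W_2-W_{++}\rangle|\le\tfrac12\langle W_{++}\rangle+L^3\,O\big(p_1^{-2}Y+(\mathfrak nY/p_1)^{1/2}\big).\tag{A3}$$

For a Hilbert–Schmidt map $B$ from hole to particle orbitals, let $b^*(B)$ be its second quantization. Then $b(B)b^*(B)\le b^*(B)b(B)+\|B\|_{\rm HS}^2$. Applying this to $(w*b)(x)$, and using the lemma, gives

$$L^{-3}|\langle W_4\rangle|\lesssim\|w\|_1Y+\Big(Y\int_q\hat w^2S_0\Big)^{1/2}.\tag{A4}$$

The same bound holds if bounded functions of $(j,k)$ are inserted in the fields. In that case $S_0$ is replaced by the correlation function of the first pair.

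Let $\Psi$ be a ground state of Eq. (12), in the full or the restricted space. Let $v_0$ be the part of Eq. (11) with $p<\kappa_0=\sqrt g\ln^{C_0}(1/g)$, and let $w$ be the rest of the potential in Eq. (12). With $\rho_q=\sum_ie^{iq\cdot x_i}$, put

$$\mathcal F=\frac1{2L^6}\sum_{q\ne0}\hat v_0\langle|\rho_q|^2\rangle.$$

By Eq. (7), $v_0$ contributes at least $g\mathcal F-Cg\kappa_0^2$ to $E$. A determinant that differs from $\Omega$ in $o(L^3)$ orbitals shows that $E\le0$. Therefore

$$Y+g\mathcal F+\frac g2\frac{\langle W_{++}[w]\rangle}{L^3}\le Cg\kappa_0^2+Cg\mathfrak n+g\,O\big(\kappa_0^{-2}Y+(\mathfrak nY/\kappa_0)^{1/2}+Y^{1/2}\big).$$

We use Eq. (A1) with $\zeta$ a large multiple of $g$ and choose $C_0$ large. The terms linear in $Y$ can then be absorbed on the left. This gives

$$Y\lesssim g^2,\qquad\mathfrak n\lesssim g,\qquad\mathcal F\lesssim g,\qquad L^{-3}\langle W_{++}[w]\rangle\lesssim g.\tag{A5}$$

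## Appendix B: Large momentum transfers

### 1. Reduction

We pass from $(0,0)$ to $(1,0)$ and then to $(1,1)$, using the Hellmann–Feynman formula. The diagonal elements of $\Sigma[v]$ are Hölder continuous in $k$, because the transverse integral in Eq. (9) is only logarithmically singular in $q_z$. Hence the diagonal elements of $\Sigma[v_m]$ and $\mathcal S$ differ by at most $C(\varepsilon^{1/2}+\kappa+M^{-2})$. Equations (A2)–(A5) give, with factors $\vartheta,\vartheta'\in[\frac12,\frac32]$,

$$\partial_{\lambda'}E=g\vartheta'L^{-3}\langle W_{++}[v_>]\rangle+O(g^2M^{-1/2}),$$

$$\partial_\lambda E=gL^{-3}\big\langle W_4[v_m]+W_4^*[v_m]+\vartheta W_{++}[v_m]\big\rangle+O(g^2M^{-2}).$$

The same formulas hold for $E^M$. For the lower bound we drop $W_{++}\ge0$. In the restricted space the lemma applies to $W_{++}$ with $\Gamma=CM^3$, and gives $L^{-3}\langle W_{++}\rangle\lesssim gM^{-5}$.

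Put $\bar v=v_<+\lambda v_m$ and $V=V[\bar v]$. Proposition 1 follows by integration over $\lambda$ once we show, in both spaces, that

$$L^{-3}\langle W_4[v_m]\rangle=g\,e_2[v_m,\bar v]+O(gM^{-1/2}).\tag{B1}$$

### 2. A commutator identity

Let $\eta=\sqrt g$. Choose a smooth cutoff $0\le\chi(\varepsilon)\le1$ that equals one on $[2\eta,M^2]$ and is supported in $[\eta,2M^2]$, with derivative $O(1/\varepsilon)$. Put $f_x^\pm=\chi G_\tau^\pm\delta_x$ and

$$b_\tau(x)=c^*(f_x^-)c(f_x^+),\qquad T=\frac12\int_0^\infty d\tau\iint v_m(x-y)b_\tau(x)b_\tau(y).$$

The operator $T$ is bounded and preserves both spaces. Since $[b_\tau,\mathcal K]=-\partial_\tau b_\tau$, the commutator $[T,\mathcal K]$ equals $W_4^\chi$, which is $W_4[v_m]$ with $\chi$ on all four fields. In an eigenstate $\langle[T,H(\lambda,0)]\rangle=0$, so

$$\langle W_4^\chi\rangle=-g\langle[T,V]\rangle-g(1-\lambda)\langle[T,\mathcal S]\rangle.\tag{B2}$$

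Each field in $T$ carries a factor at most $e^{-\eta\tau}$. Equation (A4) thus gives $L^{-3}|\langle[T,\mathcal S]\rangle|\lesssim g/\eta=\sqrt g$.

By Eq. (7) and the $f$-sum rule, the weight that $\chi$ removes from $S_\tau$ is at most

$$C\min(\eta,\tau^{-1})+Ce^{-\tau M^2}\min(1,q^2/M^2).\tag{B3}$$

Equation (A4) then gives $L^{-3}|\langle W_4-W_4^\chi\rangle|\lesssim gM^{-1/2}$.

In the Fermi sea, $L^{-3}\langle[T,V]\rangle_\Omega=-e_2^\chi[v_m,\bar v]$, where $e_2^\chi$ is Eq. (13) with $\chi$ on every line. By Eq. (B3), removing $\chi$ changes the direct part by $O(\eta/\kappa+M^{-3})$. The change in $x[v_m,v_m]$ is no larger than that in its direct counterpart, by the Schwarz inequality with the weight $1-\prod\chi\ge0$. The term $x[v_m,v_<]$ is $O(\kappa)$ with or without $\chi$.

It therefore suffices to prove

$$L^{-3}\big|\langle[T,V]\rangle-\langle[T,V]\rangle_\Omega\big|\lesssim M^6g/\kappa^2=M^{-2}.\tag{B4}$$

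Suppressing $\tau$, we use the identity

$$[b(x)b(y),V]=[b(x),V]b(y)+[b(y),V]b(x)+[b(x),[b(y),V]].\tag{B5}$$

### 3. Fluctuations of the potential

Let $\phi(x)=\sum_i\bar v(x-x_i)=\phi_0(x)+\phi_1(x)$, where $\phi_0$ comes from $v_0$ and $\phi_1$ from $w=\bar v-v_0$. A bar denotes the average over $x$. By Eq. (A5),

$$\overline{\langle|\nabla\phi_0|^2\rangle}\le8\pi\mathcal F\lesssim g.$$

The parts $b$ and $b^*$ of the density contribute $O(1)$ to $\overline{\langle\phi_1^2\rangle}$, by the argument for Eq. (A4). The parts $n_\pm$ contribute at most

$$C(\sup\hat w)\,L^{-3}\langle2W_{\pm\pm}[w]+w(0)\mathcal N\rangle\lesssim M.$$

Thus $\overline{\langle[\phi(x+r)-\phi_0(x)]^2\rangle}\lesssim M+gr^2$.

Put $m(\tau)=M^3e^{-\eta\tau/4}/(1+\tau)$, so that $\int m\,d\tau\lesssim M^3$. Equation (7) gives $\|f_x^\pm\|^2\lesssim m$. In the Landau representation, $z$ acts as $i\partial_k$, and $x_\perp$ has matrix elements $O(\sqrt{n+1})$. Hence

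$$\int|x-y|^2|f_x^\pm(y)|^2dy\lesssim(\eta^{-1}+M^5)e^{-\eta\tau/2}\lesssim m/g.$$

The infinite-volume kernels decay rapidly, and their moduli depend only on $x-y$. Their periodic images are negligible. With $\psi(y)=\phi(y)-\phi_0(x)$ we obtain

$$\overline{\int|f_x^\pm(y)|^2\langle\psi(y)^2\rangle dy}\lesssim Mm.\tag{B6}$$

### 4. The single commutators

Fix $x$ and define $O[f]=\int\bar f(y)\psi(y)c(y)dy$. From $[c(y),V]=\phi(y)c(y)$ we find

$$[b(x),V]=c^*(f_x^-)O[f_x^+]-O[f_x^-]^*c(f_x^+).$$

The subtraction of $\phi_0(x)$ cancels between the two terms.

Let $D(y,y')=\bar v(y-y')-v_0(x-y')$. Then $[\psi(y),c^*(y')]=D(y,y')c^*(y')$, and

$$\{O[f],O[f]^*\}=\int|f|^2\psi^2-\iint\bar f(y)f(y')\,c^*(y')\big[D(y,y')\psi(y')+D(y',y)\psi(y)+D(y,y')D(y',y)\big]c(y).$$

By Fourier expansion, $D$ is a superposition of products of unimodular functions of $y$ and $y'$, with total weight at most $CM$. Let $Z^2$ be the supremum of $\|O[f']\Psi\|^2+\|O[f']^*\Psi\|^2$ over all $f'$ with $|f'|=|f|$. The identity gives

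$$Z^2\le\int|f|^2\langle\psi^2\rangle+CM\|f\|Z+CM^2\|f\|^2.$$

By Eq. (B6), $\overline{Z^2}\lesssim M^2m$ for $f=f_x^\pm$. We also have

$$\{O[f^+]^*,c(f^-)\}=\int f^+\bar f^-\psi-\iint f^+(y')\bar f^-(y)D(y',y)c^*(y')c(y).$$

The mean squared norm of this operator applied to $\Psi$ is $O(M^2m^2)$. Moving $c(f^-)$ to the left in $[b,V]^*$, we conclude that

$$\overline{\|[b(x),V]^*\Psi\|^2}\lesssim M^2m^2.$$

The lemma gives $\overline{\|b(y)\Psi\|^2}\lesssim g^2$. The first two terms of Eq. (B5) therefore contribute $O(\kappa^{-2}M^4g)$ to Eq. (B4).

### 5. The double commutator

Put $\beta_{xy}=c^*(f_x^-)c(f_y^+)$ and $\Phi_{xy}=\int\bar f_x^+f_y^-\phi$. Then

$$[b(x),[b(y),V]]=-\tfrac12\{\Phi_{xy},\beta_{xy}\}-\tfrac12\{\Phi_{yx},\beta_{yx}\}+\frac1{2L^3}\sum_k\hat{\bar v}(k)\big\{[b(x),\rho_k],[b(y),\rho_{-k}]\big\}.\tag{B7}$$

Since $f_x^+\perp f_y^-$, we may replace $\phi$ by $\psi$ in $\Phi_{xy}$. Write $\frac12\{\Phi,\beta\}=\Phi\beta+\frac12[\beta,\Phi]$. By Eq. (B6), the Schwarz inequality and the lemma, the term $\Phi\beta$ contributes $O(\kappa^{-2}M^4g)$.

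The commutator of $b$ or $\beta$ with $\rho_k$ has two terms. Each is the product of an annihilator $a(f^\pm)$ and a *modulated* field, $c(e^{ik\cdot x}f^+)$ or $c^*(e^{ik\cdot x}f^-)$, with $k$ of either sign. All these fields have squared norm $O(m)$.

A modulated field is the sum of a creator and an annihilator of excitations. The annihilator is $CM^2$-regular. Indeed, $\varepsilon\le\zeta$ confines the longitudinal momentum to a set of measure $C\zeta$, modulation only shifts that momentum, and $f^\pm$ involves $O(M^2)$ Landau levels.

In $[\beta,\Phi]$ and in the last term of Eq. (B7), move the annihilators $a(f^\pm)$ to the right. The sum over $k$ has total weight $O(M)$. Apart from numbers, two kinds of term remain.

1. Two modulated fields stand to the left of two annihilators. By the lemma with $\Gamma=CM^3$, the averaged expectation is $O(mM^{3/2}g)$.
2. A coefficient $O(m)$ multiplies a modulated field and an annihilator. The creator part of the modulated field gives $O(m\mathfrak n)=O(mg)$. Its annihilator part gives $O(mM^{3/2}g)$ by the lemma.

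After integration over $v_m$ and $\tau$, these terms contribute $O(\kappa^{-2}M^{11/2}g)$. Every operator that we have estimated annihilates $\Omega$, so the remaining numbers sum to $\langle[T,V]\rangle_\Omega$. This proves Eq. (B4), and with it Proposition 1.

## Appendix C: Lower bound for small momentum transfers

Put $\kappa_1=\sqrt g/M$, $\kappa'=\kappa\ln(1/g)$ and $\Lambda=g^{1/4}$.

### 1. Two ingredients

In the Landau gauge there is a basis $e_i$ with $U(q_\perp)e_i=e^{iq_x(iL/N_\phi+tq_y)}e_{i+q_yL/2\pi}$, where the $i$ in parentheses is the basis index. Form $m_0=\lfloor\sqrt{N_\phi}\rfloor$ groups of $m_0$ consecutive vectors, and Fourier transform within each group. A group has width $O(1)$, and $U$ moves a fraction $O(|q_y|)$ of its vectors out of it. We obtain $m_0^2$ orthonormal vectors $\xi_\alpha$ with

$$\langle\xi_\alpha,U(q_\perp)\xi_\alpha\rangle=e^{iq\cdot R_\alpha}+O(|q_\perp|).\tag{C1}$$

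The $R_\alpha$ form an asymptotically square lattice with cell area $4\pi t$.

Next, for Bose operators $\beta_{j\pm}$, real $F_j$ and $\varkappa\ge0$, consider

$$\sum_j\omega_j(\beta_{j+}^*\beta_{j+}+\beta_{j-}^*\beta_{j-})+\frac\varkappa2\{X,X^*\},\qquad X=\sum_jF_j(\beta_{j+}^*+\beta_{j-}).\tag{C2}$$

Its normal-mode frequencies are the eigenvalues of $\tilde\omega=(\omega^2+2\varkappa\,\omega^{1/2}FF^T\omega^{1/2})^{1/2}$. Its lowest energy is

$${\rm Tr}(\tilde\omega-\omega)=\int\frac{d\xi}{2\pi}\ln\Big(1+\sum_j\frac{2\varkappa F_j^2\omega_j}{\xi^2+\omega_j^2}\Big).\tag{C3}$$

Take $\omega_j=u_j|q_z|$, $\varkappa=g\hat v_<s(q)$ and $F_j=1$. Subtracting the vacuum value $\sum_j\varkappa$ and summing over the pairs $\pm q$ then gives $L^3e_s$.

### 2. Kinetic energy

Let $\Psi$ be a ground state of $H(0,0)$. The branch $r=(j,\pm)$ consists of the orbitals of subband $j$ with $|k\mp k_j|<\Lambda$. All other orbitals are called *outer*, and have $\varepsilon\ge\Lambda/C$.

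Extend each branch to an infinite line of momenta by adding auxiliary orbitals of a separate species, and leave these unexcited. Let $\mathcal K_r$ be the kinetic energy of the extended branch with linear dispersion of slope $u_j$. Then $\langle\mathcal K\rangle\ge(1-C\Lambda)\sum_r\langle\mathcal K_r\rangle$.

For a single such line with unit slope, the normal-ordered densities satisfy $[J(-p),J(p)]=Lp/2\pi$. Kronig's identity [15] states that the kinetic energy equals

$$\frac{2\pi}L\Big[\sum_{p>0}J(p)J(-p)+\tfrac12J(0)^2\Big].$$

Let $J_{r,q}$ be the normal-ordered second quantization of $U(q_\perp)\otimes(k\to k+q_z)$ on the extended branch. Since $U$ is unitary, $[J_{r,q}^*,J_{r,q}]$ is a number. For each fixed $q$ with $q_z>0$, the relations

$$J_{j+,q}=(L^3s)^{1/2}\beta_{j+}^*,\qquad J_{j-,q}=(L^3s)^{1/2}\beta_{j-}$$

therefore define exact Bose operators. Operators with different $q$ need not commute, and we bound each $q$ separately.

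Fix one vector $\xi_\alpha$. Its $N_\phi^2$ translates $U(q')\xi_\alpha$ resolve $N_\phi$ times the identity. Apply Kronig's identity to the line defined by each translate, and use Parseval's formula in $q'$. The result is

$$\mathcal K_r=\frac{2\pi u_j}{LN_\phi}\sum_{q_\perp}|\langle\xi_\alpha,U(q_\perp)\xi_\alpha\rangle|^2\Big[\sum_{\pm q_z>0}J_{r,q}J_{r,q}^*+\tfrac12J_{r,q}J_{r,q}^*\big|_{q_z=0}\Big].\tag{C4}$$

All terms are nonnegative. We keep $q=0$ and the set $\mathcal D=\{\kappa_1<|q|<\kappa',\ q_z\ne0\}$. By Eq. (C1), the terms in $\mathcal D$ supply the frequencies $\omega_j$ of Eq. (C2), up to a factor $1-C\Lambda$.

The term $q=0$ equals $Z_r^2/\nu_jL^3$, where $Z_r$ is the excess charge of the branch. At fixed $N$,

$$\langle\mathcal S\rangle=\sum_r(\mu_j-\bar\mu)\langle Z_r\rangle+O(L^3Y/\Lambda).$$

Minimizing over the $Z_r$ gives $g^2c_p+O(g^2\Lambda)$ per volume.

### 3. Interaction

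For $|q|<\kappa'$ write

$$\rho_q=\sum_rF_{jj}J_{r,q}+\rho_q^{\rm out}+\mathcal R_q,$$

where $\rho^{\rm out}_q$ involves only outer orbitals. Different branches are not coupled, since they differ either in spin or by a momentum of order one. Terms with two auxiliary orbitals annihilate $\Psi$. The rest of $\mathcal R_q$ consists of Fourier components of local products of two fields, of two kinds.

1. **Transitions across the end of a branch.** Both fields may be restricted to windows of width $\kappa'$ at distance about $\Lambda$ from the Fermi point. The product has the form $a^*a$. By Parseval's formula, its contribution to $L^{-6}\sum_q\|\mathcal R_q\Psi\|^2$ is $O(\kappa'Y/\Lambda)$.
2. **Transitions between a branch and another Landau level.** The branch field has squared norm $O(\Lambda)$, and the other field may be restricted to $\varepsilon\ge1/C$. If the latter annihilates an excitation, Parseval's formula gives $O(\Lambda Y)$. For the adjoint term we must add a commutator. This is bounded by twice the squared Hilbert–Schmidt norm of the transition matrix, which is $O(L^3\Lambda q^2)$, and contributes $O(\Lambda\kappa'^5)$.

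Thus $L^{-6}\sum_{|q|<\kappa'}\|\mathcal R_q\Psi\|^2\lesssim M^Cg^{9/4}$. Outside $\mathcal D$ we use $|\rho_q|^2\ge0$. Inside $\mathcal D$ we have $g\hat v_<\le4\pi M^2$, and we use

$$\|\rho_q\Psi\|^2\ge(1-g^{1/8})\|(\rho_q-\mathcal R_q)\Psi\|^2-g^{-1/8}\|\mathcal R_q\Psi\|^2.$$

For each pair $\pm q$ we arrive at Eq. (C2), with $X$ shifted by a multiple of $\rho_q^{\rm out}$. The Hermitian and anti-Hermitian parts of $X$ belong to two independent sets of oscillators. For each set, the shift is a self-adjoint operator that commutes with those oscillators, so we may treat it as a number. A shift leaves the frequencies unchanged and keeps the potential nonnegative. It therefore cannot lower the energy below Eq. (C3).

The parameters differ from those of Eq. (15) by relative errors $O(g^{1/8})$, which cost $O(g^{9/8}\kappa^2)$. The vacuum energy outside $\mathcal D$ is $O(g\kappa_1^2)$, and the correction to $S_0$ in Eq. (16) costs $O(g\kappa^3)$. Hence

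$$E(0,0)\ge e_s+g^2c_p-O(g^2M^{-2}+M^Cg^{17/8}).$$

## Appendix D: Upper bound for small momentum transfers

Choose an $N$-particle Fermi sea $\Omega'$ whose Fermi points tend to $\pm[k_j-g(\mu_j-\bar\mu)/2k_j]$. It realizes the minimum in Eq. (10). Its exchange energy in $v_<$ differs from that of $\Omega$ by $O(g^2\kappa)$ per volume. It therefore contributes $g^2c_p+O(g^2\kappa)$ to $E^M(0,0)$. In this appendix, excitations refer to $\Omega'$.

### 1. Cells

Let $n=\lceil M^{C_1}\rceil$, with $C_1$ to be chosen, and let $d=\lceil n^{1/8}g^{-1/2}\rceil$. Divide the $z$ axis into equal intervals $\mathcal I$ of length $\ell$, with $\ell\to\pi n/\kappa'$ as $L\to\infty$. Put $\theta=2\pi/\ell$.

On each side of each Fermi point $k_*$, take a window of $nL/\ell$ consecutive momenta. For a right Fermi point, let $k_p=k_*+p\theta$, where $p$ is a half-integer with $|p|<n$. Left Fermi points are treated by reflection.

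Define the packet $\varphi_{\mathcal I,p}$ as follows. In the window that contains $k_p$, its Fourier coefficients are proportional to $\sum_ze^{i(k_p-k)z}$, where $z$ runs over the $n$ midpoints of an equal subdivision of $\mathcal I$. Outside that window they vanish. The packets are orthonormal, because they arise from two successive discrete Fourier transforms.

With $y=(k-k_p)/\theta$, their coefficients are proportional to $\sin\pi y/[n\sin(\pi y/n)]$. Those of $\varphi^0=\ell^{-1/2}\mathbf 1_{\mathcal I}e^{ik_pz}$ are proportional to $\sin\pi y/\pi y$, with the same prefactor. For $\sqrt n\le|p|\le n/2$, comparison gives

$$\|\varphi-\varphi^0\|_2^2\lesssim n^{-1/2},\qquad\|\varphi\|_\infty\lesssim\ell^{-1/2},\qquad\langle\varphi,|k-k_p|\varphi\rangle\lesssim\theta\sqrt n.\tag{D1}$$

A *cell* consists of one interval $\mathcal I$ and a $d\times d$ block of the vectors $\xi_\alpha$. Its volume is $\mathcal V=4\pi td^2\ell$. Different cells carry orthogonal orbitals, and they fill all but a vanishing fraction of the box.

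Let $k$ run over the reciprocal lattice of a cell, with $\kappa_1\le k_z=\nu\theta\le\kappa'$ and $|k_\perp|\le\kappa'$. For a right branch define

$$B_{j+,k}=(d^2\nu')^{-1/2}\sum_\alpha e^{ik\cdot R_\alpha}\sum_p|j,\xi_\alpha,\varphi_{p+\nu}\rangle\langle j,\xi_\alpha,\varphi_p|.$$

The sum runs over the $\nu'=\nu-O(\sqrt n)$ values with $p\le-\sqrt n$ and $p+\nu\ge\sqrt n$. Define $B_{j-,-k}$ in the same way on the left branch, with the conjugate phase.

We label these operators $B_a$ and put $b_a=b(B_a)$. They are orthonormal in the Hilbert–Schmidt sense, and $\|B_a\|\le d^{-1}$. Their number $N_c$ is at most $C\mathcal V\kappa'^3\le n^C$.

In each cell we act on $\Omega'$ with $e^{\mathcal G}$, where

$$\mathcal G=\sum_{k,j,j'}K_k^{jj'}b^*_{j+,k}b^*_{j'-,-k}-{\rm h.c.},\qquad e^{2K_k}=\omega^{1/2}\tilde\omega^{-1}\omega^{1/2}.$$

Here $\omega$ and $\tilde\omega$ are those of Eq. (C3) at $q=k$ and $F_j=1$. For exact bosons this is the ground state of Eq. (C2). Since $g\hat v_<(k)\le4\pi M^2$, we have $\|K\|\le C\ln M$. The trial state has $N$ particles and lies in the restricted space.

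### 2. Comparison with bosons

Within one cell,

$$[b(B),b^*(B')]={\rm Tr}\,B^*B'-\mathcal E,\qquad\|\mathcal E\Phi\|\le\|B\|\|B'\|\|\mathcal N\Phi\|.\tag{D2}$$

Let $\Xi_i$ be the norm of $\sum_ab_a^*b_a$ on states with $i$ pairs. Then $\Xi_{i+1}$ is the norm of the operator matrix $(b_ab_{a'}^*)$ on states with $i$ pairs. Equation (D2) and the Schwarz inequality give

$$\Xi_{i+1}\le1+\Xi_i+2iN_c/d^2.$$

Hence $\sum_ab_a^*b_a\le\mathcal N$ on states with $\mathcal N\le2\mathcal N_*$, where $\mathcal N_*=d^2/N_c$.

Put $\mathcal M=(N_c+\min(\mathcal N,\mathcal N_*))^4$. The generator changes $\mathcal N$ by four, and it changes $\mathcal M$ only in sectors where the last bound applies. In the state $e^{z\mathcal G}\Omega'$ we therefore have $|\partial_z\langle\mathcal M\rangle|\le C\|K\|\langle\mathcal M\rangle$. Thus $\langle\mathcal M\rangle\le M^CN_c^4$ for $0\le z\le1$. A cell has at most $Cd^2n\le n^C\mathcal N_*$ orbitals, so

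$$\langle\mathcal N\rangle\le M^CN_c,\qquad\langle\mathcal N^4\rangle\le n^C.\tag{D3}$$

Now consider $b^*(B)+b(B')$ with $\|B\|,\|B'\|\le1$. The Hilbert–Schmidt norms are at most $n^Cg^{-1/2}$. Under the bosonic Bogoliubov flow the operator norms stay below $n^C$. By Eqs. (D2) and (D3), the commutator with $\mathcal G$ differs from its bosonic value by an operator whose norm on $e^{z\mathcal G}\Omega'$ is $O(n^Cg^{1/2})$. Duhamel's formula shows that

$$e^{-z\mathcal G}[b^*(B)+b(B')]e^{z\mathcal G}\Omega'$$

is given by the bosonic formula, with an error $O(n^Cg^{1/2})$ in norm.

### 3. Kinetic energy

The generator conserves the particle number for each branch and each $\alpha$. It is invariant under $\varphi_p\to e^{\pm ip\vartheta}\varphi_p$, with the sign of the branch, and under cyclic shifts of $\alpha$ in the block. The one-body density matrix $\gamma$ is therefore diagonal in the packets and independent of $\alpha$ within a cell. Also, $\mathcal S$ keeps its value in $\Omega'$.

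Let $\mathcal K_{\rm lin}$ assign the energy $u_j|p|\theta$ to each excitation. By Eq. (D1), the kinetic energy of a cell is at most

$$\langle\mathcal K_{\rm lin}\rangle+O(\kappa'n^{-1/2})\langle\mathcal N\rangle.$$

The second term contributes $O(M^Cn^{-1/2}g^2)$ per volume.

The relation $[\mathcal K_{\rm lin},b_a^*]=u_jk_zb_a^*$ is exact. Differentiating in $z$ and using the preceding subsection, we find that $\langle\mathcal K_{\rm lin}\rangle$ equals its bosonic value $2\sum_k{\rm Tr}\,\omega\sinh^2K_k$, up to $O(n^Cg)$ per cell.

### 4. Interaction energy

The state is a product over cells of definite particle number. Its two-body density matrix is thus the Hartree–Fock expression in $\gamma$ plus one cumulant per cell. Replacing $\gamma$ by the projection of $\Omega'$ in exchange terms changes $\langle|\rho_q|^2\rangle$ by $O(\langle\mathcal N\rangle)$ per cell. Up to this error, the change of $\langle|\rho_q|^2\rangle$ is the Hartree term plus the sum of the changes of the variances within the cells.

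The induced mean density is $\ell$-periodic in $z$, with zero mean at every $x_\perp$. Its Fourier coefficients in $z$ are $O(n^C/d^2\ell)$. The Hartree energy is therefore $O(g\ell^2\,n^C/d^4\ell^2)=O(n^Cg^3)$ per volume.

Within a cell, the density fluctuation is $b^*(B)+b(B')$ with $\|B\|,\|B'\|\le1$, plus a term bounded by $\mathcal N$. Its variance has the bosonic value up to $O(n^Cg^{-1/2})$, uniformly in $q$. Multiplying by $gv_<(0)$ gives an error $O(n^Cg)$ per cell.

The bosonic value is determined by the transition densities ${\rm Tr}(e^{-iq\cdot x}B_a)$. For a right branch write these as $[\mathcal Vs(k)]^{1/2}t_a(q)$. For a left branch use the complex conjugate at $-q$. Let $\Delta(q)$ be the average of $e^{-iq\cdot x}$ over the cell, and put $\|t\|_v^2=\mathcal V\int_q\hat v_<|t|^2$. We claim that

$$\|t_a-\Delta(\cdot-k)\|_v^2\lesssim\frac{M^Cn^{-1/4}}g,\qquad\|\Delta(\cdot-k)\|_v^2=\hat v_<(k)+O\Big(\frac{M^Cn^{-1/16}}g\Big).\tag{D4}$$

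Both $t_a$ and $\Delta$ are products of a transverse and a longitudinal factor, each of modulus at most one. By Eq. (C1), the transverse factors differ by $O(|q_\perp|+\kappa')$. This contributes only $O(n^C)$ to the squared norm.

By Eq. (D1) and Plancherel's theorem, the longitudinal factors satisfy

$$\ell\int dq_z|t_z-\Delta_z|^2\lesssim M^Cn^{-1/2}.$$

Also $\int d^2q_\perp\hat v_<\le C\ln(2+\kappa/|q_z|)$, and the strip $|q_z|<g^2$ is negligible. Multiplying by the transverse area $O(n^{1/4}/g)$ proves the first claim.

For the second claim, $\mathcal V|\Delta(q-k)|^2/(2\pi)^3$ is a probability density in $q$. We distinguish three regions.

- For $|q-k|<\kappa_1n^{-1/16}$, the potential $\hat v_<$ varies by $O(M^Cn^{-1/16}/g)$.
- The complement has probability $O(Mn^{-1/16})$. Its part with $|q|>\kappa_1/2$ has $\hat v_<\lesssim M^2/g$.
- For $|q|<\kappa_1/2$ we have $|\Delta|^2\lesssim(\kappa_1\ell)^{-2}$, which contributes $O(M^Cn^{-3/4}/g)$.

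This proves Eq. (D4).

The matrix elements of $\hat v_<$ between the transition densities of a given $k$ are consequently all equal to $s(k)\hat v_<(k)$, up to the errors in Eq. (D4). The interaction energy of these modes is then $g\hat v_<s\sum_{jj'}(e^{2K_k}-1)_{jj'}$. Adding the kinetic energy gives Eq. (C3) minus its vacuum value. The errors in Eq. (D4) cost $O(M^Cn^{-1/16}g^2)$ per volume.

The sum over $k$ is a Riemann sum for $e_s$. Its mesh is $O(n^{-1/8}\sqrt g)$, and the summand varies on the scale $\kappa_1$. The omitted momenta contribute $O(g\kappa_1^2)$. Since $\mathcal V\ge g^{-3/2}$, we obtain

$$E^M(0,0)\le e_s+g^2c_p+O\big(g^2M^{-2}+M^Cn^{-1/16}g^2+n^Cg^{5/2}\big).$$

Choose first $C_1$ large and then $\alpha_0$ small. This bound and that of Appendix C then have errors $O(g^2M^{-1})$. Since $E\le E^M$, Proposition 2 follows.
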